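\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sharp variational estimates for the Schr\"odinger equation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
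\subjclass[2020]{35Q41, 42B25, 42B37}
\keywords{Schr\"odinger equation, variation operator, maximal estimate, refined decoupling, polynomial partitioning}

\begin{abstract}
For all $n\ge2$, $p\ge2$ and $r\ge1$ we determine, up to the endpoint, the Sobolev regularity required for
\[
\bigl\|V^r_{[0,1]}\{e^{it\Delta}f\}\bigr\|_{L^p(\R^n)}\lesssim\|f\|_{H^s(\R^n)}.
\]
This extends the planar theorem of Chen and Tang to every dimension, with no restriction on the exponents. The case $r=\infty$ shows that the lower bounds of Du, Kim, Wang and Zhang for the $L^p$ norm of the Schr\"odinger maximal function are sharp. In $\R^3$ the critical exponent is $30/11$. The proof rests on a new weighted restriction estimate, obtained by combining refined decoupling with two polynomial partitions made at different widths.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$. The free Schr\"odinger equation $i\partial_tu+\Delta u=0$ with $u(\cdot,0)=f\in\mathcal S(\R^n)$ is solved by
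\[
u(x,t)=e^{it\Delta}f(x)=\frac1{(2\pi)^n}\int_{\R^n}e^{i(x\cdot\xi-t|\xi|^2)}\widehat f(\xi)\,d\xi .
\]
For a function $F$ on an interval $I$ and $1\le r<\infty$, put
\[
V^r_I\{F\}=\sup_{t_0<\dots<t_J,\ t_j\in I}\Bigl(\sum_{j=1}^J|F(t_j)-F(t_{j-1})|^r\Bigr)^{1/r},
\qquad V^\infty_I\{F\}=2\sup_I|F|.
\]
Since $\sup_I|F|\le|F(t_0)|+V^r_I\{F\}$, variational estimates strengthen maximal estimates. We ask how much regularity is needed to control the time variation of $u$ in $L^p(\R^n)$. Define
\begin{gather*}
\mu_n(p)=\max\Bigl\{\frac n2-\frac np,\ \max_{1\le m\le n}\Bigl(\frac mp-\frac{m(m-1)}{2(m+1)}\Bigr)\Bigr\},\\
s_n(p,r)=\max\Bigl\{\mu_n(p),\ \frac1p+\frac1r,\ \frac2r+\frac1p-\frac12,\ \frac2r-1+\frac n2-\frac np\Bigr\}.
\end{gather*}

\begin{theorem}\label{main}
Let $n\ge2$, $2\le p\le\infty$ and $1\le r\le\infty$. The estimate
\begin{equation}\label{var}
\bigl\|V^r_{[0,1]}\{e^{it\Delta}f\}\bigr\|_{L^p(\R^n)}\lesssim\|f\|_{H^s(\R^n)}
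\end{equation}
holds if $s>s_n(p,r)$ and fails if $s<s_n(p,r)$.
\end{theorem}

\begin{remark}
The threshold for the maximal function is $s_n(p,\infty)=\mu_n(p)$. In three dimensions,
\[
\mu_3(p)=\begin{cases}3/p-3/4,&2\le p\le12/5,\\ 2/p-1/3,&12/5\le p\le30/11,\\ 3/2-3/p,&30/11\le p\le\infty.\end{cases}
\]
\end{remark}

To state the local results behind Theorem \ref{main}, put
\begin{equation}\label{ac}
a(b)=\max_{1\le m\le n}\Bigl(\frac m{m+1}-\frac{n+m}2\,b\Bigr),\qquad c(b)=2a(b)+(n+1)b-1 .
\end{equation}
Then $a(1-2/p)\ge0$ exactly when
\[
p\le p_n:=\max_{1\le m\le n}\Bigl(2+\frac4{n-1+m+n/m}\Bigr).
\]

\begin{theorem}\label{maximal}
Let $2\le p\le\infty$, $R\ge1$ and $\supp\widehat f\subset B^n(0,1)$. For every $\eps>0$,
\[
\Bigl\|\sup_{0\le t\le R}|e^{it\Delta}f|\Bigr\|_{L^p(\R^n)}\lesssim_\eps R^{\frac12\max\{a(1-2/p),0\}+\eps}\|f\|_2 .
\]
The exponent is sharp. In particular, the bound $R^\eps$ holds for all $\eps>0$ if and only if $p\ge p_n$.
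\end{theorem}

Both theorems come from the following weighted estimate.

\begin{theorem}\label{weighted}
Let $0\le b\le1-2/p_n$, $a=a(b)$ and $c=c(b)$. Let $X\subset[0,R]^{n+1}$ be a union of lattice unit cubes, at most $\gamma\rho^n$ of which meet any ball of radius $\rho\ge1$. If $\supp\widehat f\subset B^n(0,1)$, then for every $\eps>0$,
\begin{equation}\label{west}
\|e^{it\Delta}f\|_{L^2(X)}^2\lesssim_\eps R^{a+\eps}|X|^b\gamma^{1-b-c}\|f\|_2^2 .
\end{equation}
\end{theorem}

We also reach the endpoint in two ranges.

\begin{theorem}\label{endpoint}
Estimate \eqref{var} holds at $s=s_n(p,r)$ if either
\begin{enumerate}[(i)]
\item $1\le r<2$ and $2\le p\le\infty$, or
\item $2<r\le\infty$, $p_n<p<\infty$ and $\frac{n+1}p+\frac1r<\frac n2$.
\end{enumerate}
\end{theorem}

The endpoint does not always hold: it fails for $p=r=\infty$, since $H^{n/2}\not\subset L^\infty$. We do not decide the remaining endpoint cases.

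The subject goes back to Carleson's question \cite{C} on the almost everywhere convergence of $e^{it\Delta}f$ to $f$. Bourgain \cite{B} showed that $s\ge n/(2(n+1))$ is necessary. Sufficiency of $s>n/(2(n+1))$ was proved by Du, Guth and Li \cite{DGL} for $n=2$ and by Du and Zhang \cite{DZ} for $n\ge3$. Convergence at the endpoint has recently been announced in \cite{OA}; we do not use those preprints.

Theorem \ref{maximal} is due to Du, Guth and Li when $n=2$, and to Du and Zhang when $p=2$. For $n\ge3$, Du, Kim, Wang and Zhang \cite{DKWZ} found the lower bounds in \eqref{ac}. Upper bounds were obtained by Wu \cite{W}, by Cao, Miao and Wang \cite{CMW}, and by Du and Li \cite{DL}, who used the weighted estimates of \cite{DLWZ}. The best previous ranges for the bound $R^\eps$, those of \cite{DL}, compare with $p_n$ as follows.
\[
\begin{array}{c|ccc}
n&3&4&5\\ \hline
\text{Du--Li}&96/35&636/245&3648/1459\\
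p_n&30/11&18/7&42/17
\end{array}
\]
Related mixed norm estimates are due to Li, Miao and Yu \cite{LMY} and to Lin \cite{Lin}.

For the variation, Chen and Tang settled the planar problem up to the endpoint.

\begin{theoremA}[{\cite[Theorem 1.1]{CT1}}]
For $n=2$, estimate \eqref{var} holds if $s>s_2(p,r)$ and fails if $s<s_2(p,r)$.
\end{theoremA}

In \cite{CT2} they found the threshold for $n\ge3$ when $r\le2$, when $p=2$, and in several further regions. A two-dimensional set of exponents was left open. For $n=3$ it includes all pairs with $2<p<96/35$ and $r>68p/(88-27p)$. Theorem \ref{main} covers all the remaining cases.

Here is an outline of the proof.
\begin{enumerate}[(1)]
\item We factor the solution operator into matrices that pass from wave packets of length $K^j$ to wave packets of length $K^{j-1}$. We allow packets to be deleted at every level, and study a product of such matrices that is extremal for \eqref{west}.
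\item A polynomial partition at the width of the current packets splits the problem into independent smaller ones. Comparing with these, extremality gives a \emph{lower} bound for the norms of the top factors.
\item A second partition, at the fixed width of the longest packets, bounds the part of $X$ that one such packet can reach.
\item Both partitions confine the frequencies to neighbourhoods of subspaces, so refined decoupling in lower dimensions bounds each factor from above. A linear combination of the inequalities from (2), (3) and (4) gives exactly the exponents \eqref{ac}.
\end{enumerate}
The descent through varieties and the use of transverse equidistribution come from Guth \cite{G2}; see also \cite{HR}. Weighted $L^2$ bounds have been derived from refined decoupling in \cite{CIW,DORZ}, and deleting packets at many scales resembles the pruning in \cite{GMW}. The passage from weighted to variational estimates follows \cite{CT1}. The new points are the two partitions and the use of extremality in (2).

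\medskip\noindent\emph{Organization.} Section 2 lists the results that we quote. Section 3 proves Theorems \ref{weighted} and \ref{maximal} and the local variational estimates. Section 4 contains the sufficiency part of Theorem \ref{main} and the proof of Theorem \ref{endpoint}. Section 5 contains the necessity part.

\medskip\noindent\emph{Notation.} We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. The cardinality of $E$ is $\#E$. In $L^p_xL^r_t$ the time norm is taken first, and $\|A\|$ is the $\ell^2$ operator norm of a matrix.

\section{Preliminaries}

\begin{lemma}[{\cite[Corollary 1.7]{DZ}}]\label{DZ}
For $X$ and $f$ as in Theorem \ref{weighted},
\[
\|e^{it\Delta}f\|_{L^2(X)}^2\lesssim_\eps\gamma^{\frac2{n+1}}R^{\frac n{n+1}+\eps}\|f\|_2^2 .
\]
\end{lemma}

\begin{lemma}[{\cite[Theorem 4.2]{GIOW}, \cite[Theorem 1.2(a)]{DORZ}}]\label{RD}
Let $2\le k\le n+1$, $q=\frac{2(k+1)}{k-1}$ and $0<\eps'\ll\eps$. Let $F=\sum_TF_T$ be a sum of wave packets at scale $K$ for the truncated paraboloid in $\R^{n+1}$. Thus $F_T$ is essentially supported in a tube $T$ of length $K$ and radius $K^{1/2+\eps'}$, its Fourier transform is essentially supported in the corresponding $K^{-1/2}\times\dots\times K^{-1/2}\times K^{-1}$ block, and the tubes for one block have bounded overlap. Suppose that all tubes make an angle $O(K^{-1/2})$ with one $k$-dimensional subspace. If $Y$ is a union of $K^{1/2}$-cubes in a ball of radius $K$, each meeting at most $M$ tubes, then
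\[
\|F\|_{L^q(Y)}\lesssim_\eps K^\eps M^{\frac12-\frac1q}\Bigl(\sum_T\|F_T\|_q^q\Bigr)^{1/q}.
\]
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.4]{G1}}]\label{PP}
Let $0\le w\in L^1(\R^k)$ and $D_0\ge1$. There is a nonzero polynomial $P$ of degree at most $D_0$ such that the integral of $w$ over each component of $\{P\ne0\}$ is at most $C_kD_0^{-k}\int w$.
\end{lemma}

The next estimate is due to Vega (see \cite{LMY}). It follows from Plancherel's theorem in $t$, Minkowski's inequality and the Stein--Tomas theorem for spheres.

\begin{lemma}\label{Vega}
If $\supp\widehat f\subset\{1/4\le|\xi|\le4\}$ and $p\ge q_n:=\frac{2(n+1)}{n-1}$, then $\|e^{it\Delta}f\|_{L^p_xL^2_t(\R^{n+1})}\lesssim\|f\|_2$.
\end{lemma}

\begin{lemma}[\cite{B,DKWZ}]\label{lower}
Let $p\ge2$. Suppose that $\|\sup_{0\le t\le R}|e^{it\Delta}f|\|_{L^p(\R^n)}\lesssim R^\beta\|f\|_2$ for all $R\ge1$ and all $f$ with $\supp\widehat f\subset B^n(0,1)$. Then $2\beta\ge a(1-2/p)$.
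\end{lemma}

The $m$-th term of \eqref{ac} comes from Bourgain's example in $m$ variables, multiplied by a wave packet of width $R^{1/2}$ in the other variables.

\section{Local variational estimates for the Schr\"odinger equation}

\subsection{Cascades of wave packets}
Put $b_m=\frac2{m(m+1)}$. The $m$-th term in \eqref{ac} exceeds the previous one by $(b_m-b)/2$. Hence $a$ and $c$ are affine on $[0,b_n]$ and on each $[b_{m+1},b_m]$ with $m<n$, and for $1\le m\le n$,
\begin{equation}\label{vertices}
a(b_m)=\frac m{m+1}-\frac{n+m}2b_m,\qquad c(b_m)=\frac{m-1}{m+1}-(m-1)b_m .
\end{equation}
In particular $a(b_n)\ge0\ge a(1/3)$, and $c\ge0$, $b+c\le1$ on $[0,1]$. For $b=0$, Theorem \ref{weighted} is Lemma \ref{DZ}. The range $0<b<b_n$ follows from its two ends by taking a geometric mean. So we fix $b\in[b_n,1/3]$ with $a=a(b)\ge0$.

We choose, in this order, a number $0<\eta<1/2$, a large integer $N$, a small $\sigma>0$, a large integer $D_0$, and finally a large integer $L$. Put
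\[
K=L^2,\qquad R=K^N,\qquad\Lambda=L^\sigma .
\]
Through Section \ref{proof}, logarithms are to base $K$. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on all parameters except $L$. We write $A\lessapprox B$ if $A\lesssim L^{C\sigma}B$ with $C=C(n,N)$. We take $\sigma$ so small that the product of all such losses below is at most $K$. Finally,
\begin{center}
$O_*(1)$ denotes a quantity bounded in terms of $n$ and $\eta$ only, \emph{not} $N$.
\end{center}

After a rescaling we may assume that $\supp\widehat f\subset B^n(0,1/4)$. By averaging over translations, it suffices to prove \eqref{west} with the integral replaced by a sum over a nonempty set $X\subset\Z^{n+1}\cap[0,R)^{n+1}$ such that
\begin{equation}\label{ball}
\#(X\cap B^{n+1}(z,\rho))\le\gamma\rho^n\qquad(z\in\R^{n+1},\ \rho\ge1).
\end{equation}
We fix $\gamma\ge1$ and call such sets \emph{admissible}.

Fix a real $\varphi\in C_c^\infty((-1,1)^n)$, equal to $1$ on $[-\frac14,\frac14]^n$, with $\sum_{\xi\in\Z^n}\varphi(\cdot-\xi)^2=1$. A \emph{packet of level $j$} is a triple $T=(y_T,t_T,\xi_T)\in L^j\Z^n\times K^j\Z\times L^{-j}\Z^n$. We attach to it
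\begin{gather*}
I_T=[t_T,t_T+K^j),\qquad\ell_T(t)=y_T+2(t-t_T)\xi_T,\qquad\partial_T=\partial_t+2\xi_T\cdot\nabla_y,\\
T^+=\{(y,t):t\in I_T,\ |y-\ell_T(t)|\le2\Lambda L^j\},\qquad
\widehat{\phi_T}(\xi)=L^{\frac{jn}2}\varphi(L^j(\xi-\xi_T))e^{-iy_T\cdot\xi+it_T|\xi|^2}.
\end{gather*}
The intervals $I_T$ are the \emph{intervals of level $j$}. For fixed $j$ and $t_T$, the functions $\phi_T$ form a Parseval frame of $L^2(\R^n)$. We identify $(y,t)\in\Z^{n+1}$ with the packet $T=(y,t,0)$ of level $0$. Then $\langle f,\phi_T\rangle=e^{it\Delta}f(y)$.

A packet $T$ of level $j$ is a \emph{parent} of a packet $T'$ of level $j-1$, and $T'$ is a \emph{child} of $T$, if
\[
I_{T'}\subset I_T,\qquad|\xi_T-\xi_{T'}|_\infty\le2L^{1-j},\qquad|y_{T'}-\ell_T(t_{T'})|\le\Lambda L^j .
\]
Suppose that $I_{T'}\subset I_T$. Then $\langle\phi_T,\phi_{T'}\rangle$ vanishes unless the second condition holds, and integration by parts shows that it decays rapidly in $L^{-j}|y_{T'}-\ell_T(t_{T'})|$. By Schur's test, the entries for which $T$ is not a parent of $T'$ form a matrix of norm $O_M(L^{-M})$ for every $M$. Such errors are negligible in all our estimates.

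A \emph{chain} is a sequence of packets, each a parent of the previous one. If a chain leads from $T'$, of level $i$, up to $T$, then
\begin{equation}\label{nest}
T'^+\subset T^+,\qquad|\xi_T-\xi_{T'}|\lesssim L^{-i}.
\end{equation}
It follows that a given point and a given packet are joined by $\lessapprox1$ chains.

A \emph{cascade of depth $J$} consists of sets $\T_0,\dots,\T_J$ of packets of levels $0,\dots,J$, such that $\T_0=X$ is admissible and every packet lies on a chain running through all of these sets. Parents, children and chains are from now on taken inside the cascade. The \emph{descendants} of $T$ are the points of $X$ joined to $T$ by a chain. By \eqref{nest}, all $\xi_T$ are bounded.

Let $A_j$ be the matrix with rows $T'\in\T_{j-1}$ and columns $T\in\T_j$ whose entry is $\langle\phi_T,\phi_{T'}\rangle$ if $T$ is a parent of $T'$, and $0$ otherwise. Put $\E=A_1\cdots A_J$. By the frame property,
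\begin{equation}\label{trivial}
\text{the rows of $A_j$ with a fixed time $t_{T'}$ form a matrix of norm $\le2$.}
\end{equation}
In particular $\|A_j\|^2\le4K$.

\begin{proposition}\label{cascade}
Every cascade of depth $J\le N$ satisfies
\[
\|\E\|^2\le K^{O_*(1)}K^{(a+\eta)J}(\#X)^b\gamma^{1-b-c}.
\]
\end{proposition}

This implies Theorem \ref{weighted}. Indeed, take $J=N$ and use all chains starting in $X$. By the frame property, $\E$ maps the vector $(\langle f,\phi_T\rangle)_{T\in\T_N}$, of norm at most $\|f\|_2$, to $(e^{it\Delta}f(y))_{(y,t)\in X}$, up to a negligible error. We obtain \eqref{west} with $\eps=\eta+O_*(1)/N$. For a general radius, choose $L$ so that $L^{2N}$ is larger than it and comparable to it.

If one of the sets $\T_j$ is split into $\nu$ classes, then $\E$ splits into $\nu$ terms. We can therefore keep a single class and lose at most a factor $\nu$ in $\|\E\|$. We then delete the packets and points that no longer lie on a full chain, which does not change the norm. We call this a \emph{selection}. It is \emph{cheap} if $\nu\lessapprox1$.

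\subsection{Estimates for one level}
Let $1\le k\le n+1$. Level $j$ is \emph{$k$-narrow} if there is a subspace $V\subset\R^n$ of dimension $k-1$ such that
\[
\dist(\xi_T-\xi_{\widetilde T},V)\lesssim L^{-j}\quad\text{whenever $T,\widetilde T\in\T_j$ have a common child.}
\]
Every level is $(n+1)$-narrow.

\begin{lemma}\label{step}
Suppose that level $j$ is $k$-narrow, with subspace $V$.
\begin{enumerate}[(i)]
\item If every $T\in\T_j$ has at most $\nu$ children, then
\[
\|A_j\|^2\lessapprox K^{\frac k{k+1}}\bigl(\nu K^{-\frac{n+1}2}\bigr)^{\frac2{k+1}}.
\]
\item Let $\mathcal G\subset\T_{j-1}$ consist of packets with the same time. Suppose that, for each cube of side $L^j$, the points $y_{T'}$ with $T'\in\mathcal G$ that lie in the cube project into $H$ balls of radius $L^{j-1}$ in $V^\perp$. Then the rows $\mathcal G$ of $A_j$ form a matrix whose squared norm is $\lessapprox HK^{-(n+1-k)/2}$.
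\end{enumerate}
\end{lemma}

\begin{proof}
Group the parents by $t_T$ and by the cube of side $L^{-j}$ in $V^\perp$ that contains the projection of $\xi_T$. Group the children by their frequency. Each row or column meets $O(1)$ groups of the other kind. So we may fix one group of parents and one frequency $\xi'$ for the children.

Substitute $\xi=\xi'+L^{1-j}\zeta$ in the integral for $\langle\phi_T,\phi_{T'}\rangle$. Up to unimodular factors depending only on the row or only on the column, it equals $u_T(z_{T'})$, where
\begin{gather*}
z_{T'}=\bigl(L^{1-j}(y_{T'}-2(t_{T'}-t_T)\xi'),\ K^{1-j}(t_{T'}-t_T)\bigr),\qquad u_T=e^{it\Delta}g_T,\\
\widehat{g_T}(\zeta)=L^{n/2}\varphi(\zeta)\varphi(L(\zeta-\zeta_T))e^{-iL^{1-j}y_T\cdot\zeta},\qquad\zeta_T=L^{j-1}(\xi_T-\xi').
\end{gather*}
The points $z_{T'}$ are $1$-separated in $\R^n\times[0,K)$. The $u_T$ are wave packets at scale $K$, with $|u_T|\lesssim L^{-n/2}$, and the $\zeta_T$ lie within $O(1/L)$ of a translate of $V$. The packet $T$ is a parent of $T'$ exactly when $z_{T'}$ is within horizontal distance $\Lambda L$ of the axis of $u_T$. Write $F=\sum_Tv_Tu_T$.

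(i) We may restrict to a ball of radius $O(K)$. By dyadic pigeonholing, assume that $|v_T|\sim1$ for $w$ packets, that the other coefficients vanish, and that each point of the set $Z$ under consideration has $\sim M$ parents among these packets. Then $M\,\#Z\lesssim\nu w$.

Multiply $F$ by a band-limited cutoff adapted to $0\le t\le K$. After splitting into $\lessapprox1$ families, Lemma \ref{RD} applies with $\eps=\sigma$ and $K^{\eps'}\le\Lambda^{1/2}$. An $L$-cube within distance $O(L)$ of $z\in Z$ meets only tubes of parents of $z$. Since $F$ has bounded Fourier support, the sum of $|F|^q$ over $Z$ is controlled by its integral over these cubes. With $q=\frac{2(k+1)}{k-1}$, H\"older's inequality gives
\[
\sum_{z\in Z}|F(z)|^2\lessapprox(M\,\#Z)^{1-\frac2q}w^{\frac2q}L^{-n+\frac{2(n+2)}q}\lesssim\nu^{\frac2{k+1}}K^{\frac{k-1-n}{k+1}}w .
\]
For $k=1$ we have $M\lessapprox1$, and the same inequality with $q=\infty$ is immediate. This proves (i).

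(ii) At the given time, each parent has children in $\lessapprox1$ lattice cubes of side $L^j$. So we may fix one cube. At this time $F$ is a function on $\R^n$ with $\|F\|_2\le\|v\|_{\ell^2}$, whose Fourier transform is supported in a bounded part of an $O(1/L)$-neighbourhood of a translate of $V$. The points $z_{T'}$ project into $H$ unit balls of $V^\perp$. The locally constant property and Bernstein's inequality in $V^\perp$ give
\[
\sum_{T'}|F(z_{T'})|^2\lesssim H\sup_{y\in V^\perp}\int_{y+V}|F|^2\lesssim HL^{-(n+1-k)}\|F\|_2^2.\qedhere
\]
\end{proof}

\subsection{A partitioning lemma}
A partition $\Y$ of $X$ into \emph{cells} is \emph{adapted to level $j$} if the descendants of each $T\in\T_j$ lie in a single cell. The same is then true at lower levels, and we say that the packet \emph{belongs} to that cell. Given $\delta$, a line $\ell(t)=y+2t\xi$ \emph{follows} $T$ if $|\ell-\ell_T|\le\delta$ on $I_T$.

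\begin{lemma}\label{partition}
Let $\Y$ be adapted to level $j$, with cells of at most $M$ points, and let $2\Lambda L^j\le\delta\le L^{2j-3}$. Let $\pi:\R^{n+1}\to\R^k$ be the projection onto the time coordinate and $k-1$ space coordinates. After $O(1)$ cheap selections there are a number $1\le D\le D_0K$ and a refinement $\Y'$ of $\Y$, adapted to level $j-1$, with cells of $\lessapprox D^{-k}M$ points, such that the following holds.
\begin{enumerate}[(a)]
\item If a line follows two packets of $\T_{j-1}$ that have the same interval and belong to the same cell of $\Y$, then they belong to the same cell of $\Y'$.
\end{enumerate}
Moreover, one of the following holds.
\begin{enumerate}[(a)]\setcounter{enumi}{1}
\item Fix a cell of $\Y$, a line, and an interval $I$ of level $j$. The packets $T\in\T_{j-1}$ with $I_T\subset I$ that belong to the cell and are followed by the line have $\lessapprox D$ different intervals.
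\item We have $k\ge2$. After one more selection, with $K^{O_*(1)}$ classes, there are a vector $g\in\R^n$ with $|g|\sim1$, supported in the coordinates kept by $\pi$, and a polynomial $Q$ for each cell of $\Y'$, with this property. If $T\in\T_l$ belongs to the cell and $L^l\le K^{j-1}/\delta$, then
\begin{equation}\label{tangent}
|\partial_TQ|\lesssim L^{-l},\qquad|\nabla_yQ-g|\lesssim L^{-1}\qquad\text{on }T^+ .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Y\in\Y$ and put $w=\sum_{x\in Y}1_{B^k(\pi x,1)}$. The only region of generation $0$ is $\R^k$. Given a region $U$, let $P_U$ be the polynomial of Lemma \ref{PP} for $w1_U$. The intersections of $U$ with the components of $\{P_U\ne0\}$ are regions of the next generation. Stop at the first generation $i_*$ with $D_0^{i_*}\ge K$. If $D_0$ is large in terms of $\sigma$, then a region $U$ of generation $i$ has $\int_Uw\lessapprox D_0^{-ki}M$, and a line meets at most $(D_0+1)^i\lessapprox D_0^i$ such regions.

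Let $T\in\T_{j-1}$ belong to $Y$. Let $\Sigma_T$ be the projection of the closed segment of $\ell_T$ over $I_T$, and let $\Sigma_T^+$ be its closed $\delta$-neighbourhood. Let $U_T$ be the region of latest generation that contains $\Sigma_T^+$. Select so that this generation $i$ is the same for all $T\in\T_{j-1}$. Put $D=D_0^i$, and take as new cells the sets $Y\cap\pi^{-1}(U)$ with $U$ of generation $i$.

If $x$ is a descendant of $T$, then $B^k(\pi x,1)\subset U_T$. This gives adaptedness and the bound on the size of the cells. A line that follows $T$ projects into $U_T$ over $I_T$, which gives (a). If $i=i_*$, then (b) is trivial, since $I$ has only $K$ subintervals of level $j-1$.

Suppose that $i<i_*$. As $\Sigma_T^+$ is connected, $P_{U_T}$ vanishes somewhere on it. For a polynomial $Q$ of degree at most $D_0$, put
\[
\|Q\|_z^2=\sum_\alpha\delta^{2|\alpha|}|\partial^\alpha Q(z)|^2 .
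\]
For any fixed $C$ we have $\|Q\|_z\sim\sup_{B^k(z,C\delta)}|Q|$. Thus $\|Q\|_z\sim\|Q\|_{z'}$ when $|z-z'|\lesssim\delta$. Call $T$ \emph{steady} if
\[
\max_{z\in\Sigma_T}\|Q\|_z\le C_1\min_{z\in\Sigma_T}\|Q\|_z\qquad\text{for every }Q=\partial^\alpha P_{U_T},\ |\alpha|\ge0,
\]
where $C_1=C_1(n,D_0)$ is large. Select so that all packets of $\T_{j-1}$ are steady, or none is.

Suppose that none is steady, and that $\ell$ follows $T$. For some $Q=\partial^\alpha P_{U_T}$, the positive polynomial $t\mapsto\|Q\|^2_{\pi(\ell(t),t)}$, of degree at most $2D_0$, varies by a factor greater than $4^{D_0}$ on $I_T$. It therefore has a complex root within distance $|I_T|$ of $I_T$. For a given line and region, only $O(1)$ intervals have this property. The line meets $\lessapprox D$ regions, so (b) holds.

Suppose now that all are steady, and write $P=P_{U_T}$. Some $z\in\Sigma_T$ is within $\delta$ of a zero of $P$, and there
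\[
\|P\|_z\lesssim\delta\sum_{|\alpha|=1}\|\partial^\alpha P\|_z .
\]
By steadiness, this also holds at $z=\pi x$ for each descendant $x$ of $T$. Choose $\alpha'\ne0$ to maximize $\delta^{|\alpha'|}|\partial^{\alpha'}P(\pi x)|$, and lower one entry of $\alpha'$ by one to obtain $\alpha$. Then $Q=\partial^\alpha P$ satisfies
\[
0<\|Q\|_{\pi x}\sim\delta|\nabla Q(\pi x)| .
\]
By cheap selections of points we fix $\alpha$ and the dyadic size of $\|Q\|_{\pi x}/\|Q\|_0$, which lies between $R^{-O(1)}$ and $R^{O(1)}$. Multiply $Q$ by a constant in each cell, and regard it as a polynomial on $\R^{n+1}$. We may then assume that $|\nabla Q(x)|\sim1$ at all points of the cell. One more selection, with $O(L^n)$ classes, gives a vector $g$ with $|\nabla_yQ(x)-g|\le1/L$ for all $x\in X$.

Every remaining $T'\in\T_{j-1}$ has a descendant. By steadiness, $|Q|\lesssim\delta$ on the tube $\{t\in I_{T'},\ |y-\ell_{T'}(t)|\le\delta\}$. Markov's inequality for polynomials gives, on this tube,
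\begin{equation}\label{markov}
|\partial_{T'}^e\partial_y^\alpha Q|\lesssim\delta^{1-|\alpha|}K^{-e(j-1)}\qquad(e\ge0,\ |\alpha|\ge0).
\end{equation}
In particular $|\partial_{T'}Q(x)|\lesssim1/L$ at its descendants. As $|\nabla Q(x)|\sim1$, we get $|g|\sim1$ and $k\ge2$.

Finally, let $T\in\T_l$ with $L^l\le K^{j-1}/\delta$, so that $l\le j-3$. Join $T$ by a chain to some $T'\in\T_{j-1}$. The first bound in \eqref{tangent} follows from \eqref{nest} and \eqref{markov}. Two points of $T^+$ differ by $O(K^l)$ in the direction of $\ell_{T'}$ and by $O(\Lambda L^l)$ in $y$. So $\nabla_yQ$ varies on $T^+$ by $O(K^{l+1-j}+\Lambda L^l/\delta)=O(1/L)$. Since $T^+$ contains a descendant of $T$, the second bound follows.
\end{proof}

We use this lemma in a \emph{descent}. Start with $\Y=\{X\}$ and $k=n+1$. Apply the lemma for $j=J,J-1,\dots$, with widths $\delta_j$ such that $K^j/\delta_j$ increases with $j$. Whenever (c) occurs, remove from $\pi$ a coordinate in which $g$ has size $\sim1$, and replace $k$ by $k-1$. We call this a \emph{drop}. There are at most $n$ drops, and smaller cells inherit the polynomials of the cells containing them.

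When the dimension is $k$, we have vectors $g_1,\dots,g_{n+1-k}$ and, for each cell, polynomials $Q_1,\dots,Q_{n+1-k}$. The $g_i$ form a triangular system with diagonal entries of size $\sim1$. Their common orthogonal complement $V$ therefore has dimension $k-1$, and
\begin{equation}\label{V}
\dist(\xi,V)\sim\max_i|g_i\cdot\xi| .
\end{equation}
We claim that
\begin{equation}\label{narrow}
\text{if the drop to $k$ occurs at step $j$, then each level $l$ with $L^l\le K^{j-1}/\delta_j$ is $k$-narrow.}
\end{equation}
Indeed, if $T,\widetilde T\in\T_l$ have a common child, then they have a common descendant $x$, and $|\xi_T-\xi_{\widetilde T}|\lesssim L^{1-l}$. Subtracting the bounds for $\partial_TQ_i(x)$ and $\partial_{\widetilde T}Q_i(x)$ in \eqref{tangent}, and then replacing $\nabla_yQ_i(x)$ by $g_i$, gives $|g_i\cdot(\xi_T-\xi_{\widetilde T})|\lesssim L^{-l}$. Now use \eqref{V}.

\subsection{The proof of Proposition \ref{cascade}}\label{proof}
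There are finitely many cascades of depth at most $N$. Let $\Gamma$ be the maximum over them of
\[
\frac{\|\E\|^2}{K^{(a+\eta)J}(\#X)^b\gamma^{1-b-c}},
\]
and fix a cascade attaining it. For this cascade put
\[
h=\log(\#X/\gamma),\qquad\omega=\log\gamma,\qquad\Phi=\log(\|\E\|^2/\gamma).
\]
Then $\Phi=\log\Gamma+(a+\eta)J+bh-c\omega$. So it suffices to show that
\begin{equation}\label{goal}
\Phi\le aJ+bh-c\omega+O_*(1).
\end{equation}

We shall make $O(N)$ cheap selections and at most $2n$ selections with $K^{O_*(1)}$ classes. The numbers $h$ and $\Phi$ keep their original values, and the final cascade satisfies
\begin{equation}\label{still}
\log(\|\E\|^2/\gamma)\ge\Phi-O_*(1).
\end{equation}
Adaptedness, narrowness, and upper bounds for norms and cardinalities all survive later selections. We write $\N_j=\|A_{j+1}\cdots A_J\|^2$.

\medskip\noindent\textbf{Step 1: descent at the width of the packets.}
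Run a descent with $\delta_j=2\Lambda L^j$ for $j\ge4$, and do nothing at the steps $j\le3$. Let $\kappa_j$ be the dimension at the start of step $j$. We construct partitions $\Y_j$, adapted to level $j$, whose cells have at most $M_j$ points, starting from $\Y_J=\{X\}$ and $M_J=\#X$.

Call step $j$ \emph{regular} if $j\ge4$ and there is no drop at the steps $j$, $j+1$, $j+2$. Only $O_*(1)$ steps are irregular. At these we keep the partition at hand, and put $M_{j-1}=M_j$ and $d_j'=1$.

At a regular step, write $k=\kappa_j$. Lemma \ref{partition} gives $D$ and $\Y'$ satisfying (a) and (b), and \eqref{tangent} holds at levels $j$ and $j-1$ for all components of $\mathbf Q=(Q_1,\dots,Q_{n+1-k})$. In particular, level $j$ is $k$-narrow. Also, $\mathbf Q$ oscillates by less than $C\Lambda L^{j-1}$ on $T'^+$ for $T'\in\T_{j-1}$, where $C\lesssim1$.

Tile $\R^{n+1-k}$ by cubes of side $C\Lambda L^{j-1}$. Cut each cell of $\Y'$ into \emph{slices}, according to the cube containing $\mathbf Q(x)$. Select points so that the indices of these cubes are all congruent modulo $2$. The slices then form a partition $\Y_{j-1}$ adapted to level $j-1$. Select again so that every slice has between $M_{j-1}/2$ and $M_{j-1}$ points, for some $M_{j-1}$. Each cell of $\Y'$ then contains $\lessapprox H$ slices, where
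\[
H=D^{-k}M_j/M_{j-1}\gtrapprox1.
\]

Group the packets of $\T_{j-1}$ by their time and their cell in $\Y'$. The line $\ell_T$ of a parent follows its children. So, by (a) and (b), each parent has children in $\lessapprox D$ groups.

Fix a group, with time $t'$, and a cube $\Box$ of side $L^j$ containing $y_{T'}$ for some $T'$ in the group. If $T$ is a parent of $T'$, then $\Box\times\{t'\}\subset T^+$. Hence \eqref{tangent} gives
\[
Q_i(y,t')=\text{const}+g_i\cdot y+O(L^{j-1})\qquad(y\in\Box).
\]
On the other hand, the values $\mathbf Q(y_{T'},t')$ for the group lie within $O(\Lambda L^{j-1})$ of $\lessapprox H$ points. By \eqref{V}, the hypothesis of Lemma \ref{step}(ii) holds with $\lessapprox H$ balls. Together with \eqref{trivial}, this gives
\[
\|A_j\|^2\lessapprox D\chi,\qquad\chi=\min\{1,HK^{-(n+1-k)/2}\}.
\]
Put $d_j'=\log(D\chi)$. We have $M_j/M_{j-1}=D^kH\ge D^k\chi K^{(n+1-k)/2}$, with $D\ge1\ge\chi$. So at every regular step,
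\begin{equation}\label{cells}
\log\frac{M_j}{M_{j-1}}\ge k'd_j'+\frac{n+1-\kappa_j}2\qquad\text{for all real }k'\in[1,\kappa_j].
\end{equation}
At all steps, $\|A_j\|^2\lessapprox K^{d_j'}$ and $d_j'=O_*(1)$.

\medskip\noindent\textbf{Step 2: descent at a fixed width.}
Start again from the trivial partition. Run a descent with $\delta_j=2\Lambda L^J$ for $2j\ge J+4$, and do nothing at the other steps $j>J/2$. Let $\widetilde\kappa_j$ be the dimension at the start of step $j$. Put $\widetilde d_j=\log D$ when (b) holds, and $\widetilde d_j=1$ at the $O_*(1)$ other steps. Thus $0\le\widetilde d_j\le1+\log D_0$.

For $T\in\T_J$, the line $\ell_T$ follows every packet below $T$ on a chain. By induction, using (a) and (b), we obtain the following for $\lfloor J/2\rfloor\le j\le J$. The descendants of $T$ occupy
\begin{equation}\label{intervals}
\lessapprox K^{\sum_{l>j}\widetilde d_l}
\end{equation}
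intervals of level $j$. Those in one interval lie in one cell, and the logarithm of its cardinality is at most $\omega+h-\sum_{l>j}\widetilde\kappa_l\widetilde d_l+O_*(1)$.

For $j=\lfloor J/2\rfloor$, the descendants in one interval also lie in a ball of radius $\lessapprox K^{J/2}$, to which \eqref{ball} applies. Hence every $T\in\T_J$ has at most $\gamma K^{h_1+\tau+O_*(1)}$ descendants, where
\begin{equation}\label{h1}
\tau=\sum_{l>J/2}\widetilde d_l,\qquad h_1=\min\Bigl\{\frac{nJ}2,\ h-\sum_{l>J/2}\widetilde\kappa_l\widetilde d_l\Bigr\}.
\end{equation}

Next, by \eqref{trivial}, the rows of $A_{j+1}\cdots A_J$ with a fixed time form a matrix of norm $O(1)$. It involves only those $T\in\T_J$ that have descendants in the corresponding interval. Summing over the intervals and using \eqref{intervals},
\begin{equation}\label{Nthick}
\log\N_j\le\sum_{l>j}\widetilde d_l+O_*(1)\qquad(\lfloor J/2\rfloor\le j\le J).
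\end{equation}

\medskip\noindent\textbf{Step 3: decoupling.}
For $1\le i\le n$, let $j_i'$ be the step at which the first descent drops to dimension $i$, with $j_i'=0$ if it never does. Define $j_i''$ in the same way for the second descent, with $j_i''=J/2$ if it never does. Put
\[
j_0=0,\qquad j_i=\max\{j_i',\,2j_i''-J\},\qquad k_l=1+\#\{1\le i\le n:j_i<l\}.
\]
The integers $j_i$ are nondecreasing and at most $J$. For $0\le i\le n$,
\begin{equation}\label{dims}
\kappa_l\ge i+1\quad\text{if }l>j_i,\qquad\widetilde\kappa_l\ge i+1\quad\text{if }l>(J+j_i)/2 .
\end{equation}
By \eqref{narrow}, every level $l\le j_i-3$ is $i$-narrow. So level $l$ is $k_l$-narrow, with $O_*(1)$ exceptions.

For $l=1,\dots,J$ in turn, select so that every $T\in\T_l$ has between $\nu_l$ and $2\nu_l$ children. A packet that survives the later selections keeps all its children. So in the end each $T\in\T_j$ has $\gtrapprox\nu_1\cdots\nu_j$ descendants. Put
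\[
W_j=\log(\nu_1\cdots\nu_j)-\omega-\frac{n+1}2j .
\]
The tube $T^+$ is covered by $O(L^j)$ balls of radius $\lessapprox L^j$, and it contains $\lessapprox L^{(n+2)j}$ lattice points. From this, \eqref{ball} and Step 2, we get
\begin{equation}\label{W}
W_0=-\omega,\qquad W_j\le\min\Bigl\{0,\frac j2-\omega\Bigr\}+O_*(1),\qquad W_J+\frac{n+1}2J\le h_1+\tau+O_*(1).
\end{equation}

If level $l$ is $k_l$-narrow, let $d_l$ be the minimum of $d_l'$ and $(k_l+2W_l-2W_{l-1})/(k_l+1)$. Otherwise put $d_l=d_l'$. By Lemma \ref{step}(i), $\|A_l\|^2\lessapprox K^{d_l}$ for all $l$. Both $d_l$ and $W_l-W_{l-1}$ are $O_*(1)$, and with $O_*(1)$ exceptions,
\begin{equation}\label{dec}
(k_l+1)d_l\le k_l+2(W_l-W_{l-1}).
\end{equation}
No more selections will be made.

\medskip\noindent\textbf{Step 4: extremality.}
The matrix $A_1\cdots A_j$ is block diagonal with respect to $\Y_j$. Each block comes from a cascade of depth $j$ on at most $M_j$ points. By the definition of $\Gamma$,
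\[
\|\E\|^2\le\Gamma K^{(a+\eta)j}M_j^b\gamma^{1-b-c}\N_j .
\]
Comparing with \eqref{still}, we find
\[
\log\N_j\ge(a+\eta)(J-j)+b\log(M_J/M_j)-O_*(1).
\]
Put
\[
\theta_l=\max\{1-b\kappa_l,\eta\},\qquad e_l=a+\eta+b\,\frac{n+1-\kappa_l}2 .
\]
Apply \eqref{cells} with $k'=(1-\theta_l)/b\in[1,\kappa_l]$, and use $d_l\le d_l'$. For every $j$ this gives
\begin{equation}\label{two}
\sum_{l>j}d_l+O_*(1)\ge\log\N_j\ge\sum_{l>j}\bigl(e_l+(1-\theta_l)d_l\bigr)-O_*(1).
\end{equation}
Thus every tail sum of $\theta_ld_l-e_l$ is at least $-O_*(1)$. The weights $(1-\theta_l)/\theta_l$ are nonnegative, nondecreasing in $l$, and at most $1/\eta$. Summation by parts therefore gives
\[
\sum_{l>j}(1-\theta_l)d_l\ge\sum_{l>j}\frac{1-\theta_l}{\theta_l}e_l-O_*(1).
\]
Inserting this into \eqref{two}, we obtain $\log\N_j\ge\sum_{l>j}e_l/\theta_l-O_*(1)$.

We claim that $e_l/\theta_l\ge(\kappa_l-1)/\kappa_l$. If $\theta_l=\eta$, this follows from $a\ge0$, and the case $\kappa_l=1$ is trivial. Otherwise it follows from
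\[
a+b\,\frac{n+\kappa_l-1}2\ge\frac{\kappa_l-1}{\kappa_l},
\]
which is part of \eqref{ac}. By \eqref{dims}, we conclude that for $1\le m\le n$,
\begin{equation}\label{frost}
\log\N_j\ge\frac m{m+1}(J-j)-O_*(1)\qquad(j_m\le j\le J).
\end{equation}
By \eqref{two} and \eqref{Nthick}, the same lower bound holds for $\sum_{l>j}d_l$, and also for $\sum_{l>j}\widetilde d_l$ if $j\ge\lfloor J/2\rfloor$.

\medskip\noindent\textbf{Step 5: conclusion.}
In this step we omit the errors $O_*(1)$. Fix $1\le m\le n$ and put $S=\sum_{i=m}^n(J-j_i)$.

We first bound $\Phi$ from above. For $l>j_m$ we have $k_l=m+\#\{m\le i\le n:j_i<l\}$. Summing \eqref{dec} over these $l$ gives
\[
(m+1)\sum_{l>j_m}d_l+\sum_{i=m}^n\sum_{l>j_i}d_l\le m(J-j_m)+S+2(W_J-W_{j_m}).
\]
By \eqref{frost}, the double sum is at least $\frac m{m+1}S$. Hence
\[
\sum_{l>j_m}d_l\le\frac m{m+1}(J-j_m)+\frac S{(m+1)^2}+\frac2{m+1}(W_J-W_{j_m}).
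\]
For $1\le i\le m$, inequality \eqref{dec} gives
\[
\sum_{j_{i-1}<l\le j_i}d_l\le\frac i{i+1}(j_i-j_{i-1})+\frac2{i+1}(W_{j_i}-W_{j_{i-1}}).
\]
Now $\Phi\le W_0+\sum_ld_l$ by \eqref{still}. Adding the bounds above, with $z_i=j_i-2W_{j_i}$, we get
\begin{equation}\label{upper}
\Phi\le\frac m{m+1}J+\frac S{(m+1)^2}+\frac2{m+1}W_J-\sum_{i=1}^{m-1}\frac{z_i}{(i+1)(i+2)} .
\end{equation}

We next bound $h$ from below. By \eqref{h1} and \eqref{dims},
\[
h\ge h_1+\sum_{i=0}^n\ \sum_{l>(J+j_i)/2}\widetilde d_l .
\]
For $i<m$, the inner sum is at least $\tau-j_i/2$. For $i\ge m$, it is at least $\frac m{m+1}\cdot\frac{J-j_i}2$ by \eqref{frost}. Moreover, \eqref{W} and $h_1\le nJ/2$ give
\[
h_1+m\tau\ge mW_J+\frac{m(n+1)}2J-(m-1)h_1\ge mW_J+\frac{n+m}2J .
\]
Therefore
\begin{equation}\label{hlower}
h\ge\frac{n+m}2J+\frac{mS}{2(m+1)}+mW_J-\frac12\sum_{i=1}^{m-1}j_i .
\end{equation}

Multiply \eqref{hlower} by $b_m=\frac2{m(m+1)}$ and subtract from \eqref{upper}. The terms in $S$ and $W_J$ cancel. By \eqref{W}, $z_i\ge\max\{j_i,2\omega\}$. So
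\begin{align*}
\Phi-b_mh&\le a(b_m)J-\sum_{i=1}^{m-1}z_i\Bigl(\frac1{(i+1)(i+2)}-\frac1{m(m+1)}\Bigr)\\
&\le a(b_m)J-2\omega\Bigl(\frac12-\frac1{m+1}-\frac{m-1}{m(m+1)}\Bigr)=a(b_m)J-c(b_m)\omega,
\end{align*}
where we used \eqref{vertices}. This holds for every $1\le m\le n$. Our $b$ lies between two consecutive numbers $b_m$, and $a$ and $c$ are affine there. A convex combination gives \eqref{goal}. This proves Proposition \ref{cascade}, and with it Theorem \ref{weighted}.\qed

\subsection{Mixed norms and the local variation}
From now on $R\ge1$ is an arbitrary integer and $u=e^{it\Delta}f$. For $1\le r\le\infty$ and smooth $F$,
\begin{equation}\label{elementary}
\sup_{[0,R]}|F|+V^r_{[0,R]}\{F\}\lesssim\|F\|_{L^r[0,R]}+\|F'\|_{L^r[0,R]}.
\end{equation}
Indeed, the increments inside one unit interval $I$ add up to at most $\int_I|F'|$. The other increments have at most two endpoints in each $I$, and $\sup_I|F|\le\int_I(|F|+|F'|)$.

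\begin{lemma}\label{curve}
Let $2\le p\le p_n$, $b=1-2/p$ and $2/r=c(b)$. If $\widehat f$ is supported in a fixed ball, then
\[
\|u\|_{L^p_xL^r_t(\R^n\times[0,R])}\lesssim_\eps R^{a(b)/2+\eps}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
Theorem \ref{weighted} extends to any fixed ball of frequencies by rescaling. Applying it to the derivatives of $u$ and using Sobolev embedding, we may replace its left side by $\sum_{\Box\subset X}\sup_\Box|u|^2$, where $\Box$ runs over unit cubes.

Let $\|f\|_2=1$, and consider first $[0,R]^{n+1}$. The cubes with $\sup_\Box|u|\le R^{-n-1}$ contribute $O(1)$. As in \cite{CT1}, sort the others by the dyadic size $\lambda$ of $\sup_\Box|u|$, and then by the dyadic number $\gamma$ of cubes of size $\lambda$ above the same spatial cube. There are $O(\log^2(2R))$ classes. If a class lies above $E$ spatial cubes, then its union has measure $\sim\gamma E$ and satisfies the ball condition with constant $O(\gamma)$. Hence
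\[
\lambda^2\gamma E\lesssim R^{a+\eps}(\gamma E)^b\gamma^{1-b-c},
\]
that is, $\lambda\gamma^{1/r}E^{1/p}\lesssim R^{(a+\eps)/2}$. Summing over the classes proves the bound on $[0,R]^{n+1}$.

Let $\psi\in C_c^\infty$ equal $1$ on the given ball. The kernel of the multiplier $e^{-it|\xi|^2}\psi(\xi)$ is $O_M(|x|^{-M})$ for $|x|\ge CR$ and $0\le t\le R$. Tile $\R^n$ by cubes $\Box_i$ of side $R$, $i\in\Z^n$, and split $f$ accordingly. The norm of $u$ over $\Box_i\times[0,R]$ is then
\[
\lesssim R^{a/2+\eps}\sum_{i'}(1+|i-i'|)^{-n-1}\|f\|_{L^2(\Box_{i'})}.
\]
Since $\ell^2\subset\ell^p$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
For $p\le p_n$, apply Lemma \ref{curve} to $f$ and $\Delta f$, and use \eqref{elementary}. For $p>p_n$, interpolate with $\|u\|_\infty\lesssim\|f\|_2$. Sharpness follows from Lemma \ref{lower}, since the exponent clearly cannot be negative.
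\end{proof}

For $2\le p\le\infty$ define
\[
\beta(p,r)=\begin{cases}\max\bigl\{0,\ \frac12a(1-\frac2p),\ \frac{n+1}{2p}+\frac1{2r}-\frac n4\bigr\},&2\le r\le\infty,\\[3pt] \frac1r-\frac12+\beta(p,2),&1\le r<2.\end{cases}
\]

\begin{lemma}\label{local}
If $\supp\widehat f\subset\{1/4\le|\xi|\le4\}$, $2\le p\le\infty$ and $1\le r\le\infty$, then
\[
\|u\|_{L^p_xL^r_t(\R^n\times[0,R])}+\bigl\|V^r_{[0,R]}\{u\}\bigr\|_{L^p(\R^n)}\lesssim_\eps R^{\beta(p,r)+\eps}\|f\|_2 .
\]
For $r\le2$ one may take $\eps=0$.
\end{lemma}

\begin{proof}
By \eqref{elementary} it suffices to bound the first term. For $r=2$, interpolate the conservation of the $L^2$ norm with Lemma \ref{Vega}. For $r<2$, use H\"older's inequality in $t$.

Let $r>2$. Define $r(p)$ by $2/r(p)=c(1-2/p)$ for $p\le p_n$, by $\frac{n+1}p+\frac1{r(p)}=\frac n2$ for $p_n\le p\le q_n$, and by $r(p)=2$ for $p\ge q_n$. Then $\beta(p,r)$ is affine in $1/r$ for $2\le r\le r(p)$, and constant for $r\ge r(p)$. The estimate at $r=r(p)$ is Lemma \ref{curve} if $p\le p_n$, and Lemma \ref{Vega} if $p\ge q_n$. For intermediate $p$ it follows from these by H\"older's inequality. By \eqref{elementary}, we also have the estimate at $r=\infty$. H\"older's inequality now gives all $r$.
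\end{proof}

\section{The proof of the sufficiency part in Theorem \ref{main}}

Let $f=\sum_\lambda f_\lambda$ be an inhomogeneous Littlewood--Paley decomposition, with $\lambda\ge1$ dyadic. The term $f_1$ is handled by \eqref{elementary} and Bernstein's inequality. For $\lambda\ge2$, write $f_\lambda(x)=\lambda^{n/2}g(\lambda x)$. Then $e^{it\Delta}f_\lambda(x)=\lambda^{n/2}e^{i\lambda^2t\Delta}g(\lambda x)$, and Lemma \ref{local} with $R=\lambda^2$ gives
\[
\bigl\|V^r_{[0,1]}\{e^{it\Delta}f_\lambda\}\bigr\|_{p}\lesssim\lambda^{\frac n2-\frac np+2\beta(p,r)+2\eps}\|f_\lambda\|_2 .
\]
A direct computation shows that
\[
\frac n2-\frac np+2\beta(p,r)=\begin{cases}\max\bigl\{\mu_n(p),\ \frac1p+\frac1r\bigr\},&r\ge2,\\[3pt] \frac2r-1+\max\bigl\{\frac n2-\frac np,\ \frac1p+\frac12\bigr\},&r<2.\end{cases}
\]
This equals $s_n(p,r)$. Summing over $\lambda$ proves \eqref{var} for $s>s_n(p,r)$.\qed

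\begin{proof}[Proof of Theorem \ref{endpoint}]
Both parts are standard consequences of Lemma \ref{local}.

(i) For $1\le r<2$ we have $V^r_{[0,1]}\{F\}\lesssim\|F\|_{H^{1/r}[0,1]}$. To see this, bound the increment over an interval $I$ by $|I|^{1/r-1/2}[F]_{H^{1/r}(I)}$, using Morrey's inequality. Then apply H\"older's inequality and the superadditivity of the squared seminorms.

Let $\chi\in\mathcal S(\R)$ have compactly supported Fourier transform, with $\chi\ge1$ on $[0,1]$. The time frequencies $\tau$ of $\chi(t)e^{it\Delta}f_\lambda$ satisfy $1+|\tau|\sim\lambda^2$. By Plancherel's theorem and Minkowski's inequality,
\[
\bigl\|V^r_{[0,1]}\{e^{it\Delta}f\}\bigr\|_p^2\lesssim\sum_\lambda\lambda^{4/r}\|\chi\,e^{it\Delta}f_\lambda\|_{L^p_xL^2_t}^2 .
\]
Apply the rescaled Lemma \ref{local}, with time exponent $2$ and $\eps=0$, on each unit time interval. The right side is then $\lesssim\sum_\lambda\lambda^{2s_n(p,r)}\|f_\lambda\|_2^2$.

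(ii) We remove the $\eps$ by a $TT^*$ argument; compare \cite[Lemma 2.1]{Lin}. Choose $\theta<1$ such that $\theta p,\theta r\ge2$ and $\beta(\theta p,\theta r)=0$. Let $\mathcal U$ be $e^{it\Delta}$ composed with a smooth frequency cutoff to $\{1/4\le|\xi|\le4\}$. Split the kernel of $\mathcal U\mathcal U^*$ smoothly into the pieces where $1+|t-t'|\sim2^j$.

By the dispersive estimate, the $j$-th piece maps $L^1$ to $L^\infty$ with norm $O(2^{-jn/2})$. It also maps $L_x^{(\theta p)'}L_t^{(\theta r)'}$ to $L_x^{\theta p}L_t^{\theta r}$ with norm $O(2^{j\eps})$. Indeed, the time cutoff is an average of modulations, so Lemma \ref{local} and its dual give this bound between any two intervals of length $2^j$. Only $O(1)$ intervals interact with a given one, and the bounds sum because $\theta p,\theta r\ge2$. Interpolating and summing in $j$, we get $\mathcal U:L^2\to L^p_xL^r_t(\R^{n+1})$.

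By \eqref{elementary} and rescaling, $f\mapsto V^r_{[0,1]}\{e^{it\Delta}f\}$ maps $B^{n/2-n/p}_{2,1}$ to $L^p$. For fixed $r$, this holds on an open interval of exponents $p$. Real interpolation gives a bound from $H^{n/2-n/p}$ to $L^{p,2}\subset L^p$.
\end{proof}

\section{The proof of the necessity part in Theorem \ref{main}}

Assume that \eqref{var} holds. The examples in this section are known; see \cite{CT1,CT2,DKWZ}.

\subsection{Counterexamples with coherent phase}
Let $\lambda$ be large, $\xi_0=\lambda e_1$ and $\Omega\subset\{|\xi|\sim\lambda\}$. Suppose that for each $x$ in a set $U$ there is an interval $I_x\subset[0,1]$, of length $\tau\ge\pi\lambda^{-2}$, such that
\[
\bigl|x\cdot(\xi-\xi_0)-t(|\xi|^2-\lambda^2)\bigr|\le1\qquad(\xi\in\Omega,\ t\in I_x).
\]
Take a smooth $\widehat f$ with $0\le\widehat f\le1_\Omega$ and $\int\widehat f\ge|\Omega|/2$. Then $\operatorname{Re}(e^{-ix\cdot\xi_0+it\lambda^2}u(x,t))\gtrsim|\Omega|$ on $I_x$. Times spaced $\pi\lambda^{-2}$ apart give $\gtrsim\lambda^2\tau$ increments of size $\gtrsim|\Omega|$. So \eqref{var} forces
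\[
\lambda^s\gtrsim|\Omega|^{1/2}(\lambda^2\tau)^{1/r}|U|^{1/p}.
\]
Write $x=(x_1,x')$ and $U_0=\{0\le x_1\le\lambda,\ |x'|\le1\}$, and let $\rho>0$ be a small constant. The following choices satisfy the phase condition.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{l|l|l|l}
\Omega&U&I_x&\text{lower bound for }s\\ \hline
|\xi-\xi_0|\le\rho\lambda&|x|\le1/\lambda&[0,\pi\lambda^{-2}]&\frac n2-\frac np\\
|\xi-\xi_0|\le\rho&U_0&\frac{x_1}{2\lambda}+[0,\lambda^{-1}]&\frac1p+\frac1r\\
|\xi_1-\lambda|\le\rho/\lambda,\ |\xi'|\le\rho&U_0&[0,1]&\frac2r+\frac1p-\frac12\\
\bigl||\xi|-\lambda\bigr|\le\rho/\lambda&|x|\le\rho/\lambda&[0,1]&\frac2r-1+\frac n2-\frac np
\end{array}
\]

\subsection{Counterexamples in the range $s<\mu_n(p)$}
Let $s'>s$. By the first example, $s'>\frac n2-\frac np$, so $H^{s'}\subset L^p$. Hence \eqref{var} implies
\[
\Bigl\|\sup_{0\le t\le1}|e^{it\Delta}f|\Bigr\|_p\lesssim\|f\|_{H^{s'}}.
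\]
Rescaling by $\lambda=R^{1/2}$ gives the hypothesis of Lemma \ref{lower} with $2\beta=s'-\frac n2+\frac np$. Therefore
\[
s'\ge\frac n2-\frac np+a\Bigl(1-\frac2p\Bigr)=\max_{1\le m\le n}\Bigl(\frac mp-\frac{m(m-1)}{2(m+1)}\Bigr).
\]
Letting $s'$ decrease to $s$ and using the table, we obtain $s\ge s_n(p,r)$. This completes the proof of Theorem \ref{main}.\qed

\end{document}
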